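\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\la}{\lambda}
\newcommand{\sw}{\mathsf w}
\newcommand{\sa}{\mathsf a}
\newcommand{\sn}{\mathsf n}
\newcommand{\T}{\mathsf T}
\DeclareMathOperator{\Tr}{Tr}
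\allowdisplaybreaks

\begin{document}
\title{Hessian spectrum at the global minimum and absence of marginal stability in two-dimensional vector glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Hessian at the global minimum of the elastic manifold with $N$ components, and of vector spin glasses in a random potential, on lattices of dimension one and two. For the elastic manifold at $N=\infty$, the replica method predicts either a spectral gap or a marginally stable phase. We prove that neither exists at finite $N$. At every strength of the disorder, the inverse Hessian decays exponentially, and the mean number of eigenvalues below $\la$ per site is $\sa\la^{5/2}(1+O(\la^\theta))$, uniformly in the volume. This is the integrated form of the $\omega^4$ law of Gurarie and Chalker. The spin interactions may be arbitrarily frustrated. The proof uses no monotonicity, no small parameter and no uniqueness of infinite-volume ground states.
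\end{abstract}

\section{Introduction}
In 1970, Larkin \cite{La70} found that arbitrarily weak impurities destroy the crystalline order of a vortex lattice. The elastic manifold, which abstracts his setting, has become a basic model of a glass with continuous degrees of freedom. Its small vibrations and its linear response are governed by the Hessian of the energy at the global minimum. When the number $N$ of components tends to infinity, the replica method applies \cite{MP91}, and the bottom of the Hessian spectrum distinguishes the phases. Here we determine the bottom of the spectrum when $N$ is fixed and the volume is large.

Let $\Omega=(\mathbb Z/L\mathbb Z)^d$ with $L\ge3$ and graph distance $|x-y|$, and put $n=L^d$. The first model is the \emph{elastic manifold}
\begin{equation}\label{eq:em}
\cH(u)=\frac12\sum_{x,y\in\Omega}A_{xy}\langle u_x,u_y\rangle+\sum_{x\in\Omega}V_x(u_x),\qquad A=\mu-t\Delta,\quad u_x\in\R^N .
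\end{equation}
Here $\mu,t>0$ and $\Delta$ is the lattice Laplacian. The $V_x$ are independent centered Gaussian fields with $V_x(0)=0$ and
\[
\E(V_x(z)-V_x(z'))^2=ND\Big(\frac{|z-z'|^2}N\Big),\qquad D(r)=D_0r+\int_{(0,\infty)}(1-e^{-r\tau^2})\,\nu(\dd\tau),
\]
where $D_0\ge0$. This includes both short-range and long-range correlated fields.

The second model is a \emph{vector spin system} with $u_x$ in the unit sphere $S^N\subset\R^{N+1}$:
\begin{equation}\label{eq:spin}
\cH(u)=\sum_{\langle xy\rangle}W_{xy}(u_x,u_y)+\sum_{x\in\Omega}V_x(u_x),\qquad V_x(u_x)=\sum_{p=1}^{p_0}\gamma_p\langle g_x^{(p)},u_x^{\otimes p}\rangle .
\end{equation}
The first sum is over edges, and the $W_{xy}$ are arbitrary deterministic functions with $\|W_{xy}\|_{C^5}\le w$. The $g_x^{(p)}$ are independent standard Gaussian tensors, and $\gamma_1>0$. The choice $W_{xy}=J_{xy}\langle u_x,u_y\rangle$ gives the XY and Heisenberg spin glasses in a random field, for every realization of bounded couplings $J_{xy}$.

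In both models the global minimum $u^*$ is almost surely unique and nondegenerate. Let $\cM$ be the Hessian at $u^*$, taken in the Riemannian sense for \eqref{eq:spin}. We regard $\cM$ and $G=\cM^{-1}$ as matrices indexed by $\Omega$ with $N\times N$ entries. Let $\sn(\la)$ be the number of eigenvalues of $\cM$ in $[0,\la]$.

Two conflicting pictures from physics motivate this work. Fyodorov and Le Doussal \cite{FLD18,FLD20} computed the spectrum of $\cM$ for \eqref{eq:em} at $N=\infty$. They found a gap above the Larkin mass and in the phase with one step of replica symmetry breaking. In the phase of full replica symmetry breaking, which occurs for $d=1$ and $d=2$, they found a square-root edge at zero. Then $\sn(\la)$ is of order $\la^{3/2}$ and the susceptibility $(Nn)^{-1}\Tr\cM^{-2}$ diverges. This is called \emph{marginal stability}. They also pointed out that the problem for small $N$ is hard even at the level of physics.

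Gurarie and Chalker \cite{GC03}, following \cite{IKP87}, predicted instead that the density of the frequencies $\omega=\sqrt\la$ vanishes like $\omega^4$ in any disordered ground state without Goldstone modes. In integrated form this says that $\sn(\la)$ is of order $\la^{5/2}$. Their argument treats one anharmonic oscillator. It extends to a lattice only under the hypothesis that the soft modes are localized, and this hypothesis fails in a marginally stable phase. We prove that the second picture is correct for $d\le2$.

\medskip
\textbf{Assumption I} (Smoothness). In \eqref{eq:em}, $0<\int\tau^{12}\nu(\dd\tau)<\infty$.

\textbf{Assumption II} (Random anisotropy). In \eqref{eq:spin}, $\gamma_2\gamma_3\ne0$.
\medskip

Assumption I is always in force and makes $V_x$ of class $C^5$. In \eqref{eq:em} we fix $\mu_1>0$ and allow any $\mu\in[e^{-n},\mu_1]$. Positive constants $c,C,\theta$ may change from line to line. They depend on $d,N$ and on $(t,D,\mu_1)$ or $(w,(\gamma_p))$. They never depend on $L$, $\mu$ or the choice of the $W_{xy}$.

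\begin{theorem}[Localization of the response]\label{th:loc}
Let $d\le2$ and $N\ge1$. In both models,
\begin{equation}\label{eq:loc}
\E\|G_{xy}\|^{1/2}\le Ce^{-c|x-y|}\qquad\text{for all }x,y\in\Omega .
\end{equation}
\end{theorem}

\begin{theorem}[Quartic law]\label{th:quartic}
Let $d\le2$ and $N\ge1$. Consider \eqref{eq:em}, or \eqref{eq:spin} under Assumption II. There is a number $\sa\in[c,C]$, which does not depend on $\la$, such that
\begin{equation}\label{eq:quartic}
\Big|\frac1n\E\,\sn(\la)-\sa\la^{5/2}\Big|\le C\la^{5/2+\theta}\qquad\text{for }0<\la\le1 .
\end{equation}
The same conclusion holds in any dimension in which \eqref{eq:loc} holds.
\end{theorem}

In particular $n^{-1}\E\Tr\cM^{-2}\le C$, so the Hessian is never marginally stable. For the elastic manifold we can also pass to infinite volume and then remove the mass.

\begin{theorem}[Elastic manifold]\label{th:em}
For all $d,N\ge1$ and $\mu>0$, the empirical spectral measure of $\cM$ converges weakly in probability, as $L\to\infty$, to a deterministic measure $\rho_\mu$. The weak limit $\rho_0=\lim_{\mu\downarrow0}\rho_\mu$ exists. If $d\le2$, then for every $\mu\in[0,\mu_1]$ there is $\sa_\mu\in[c,C]$ such that
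\[
\big|\rho_\mu([0,\la])-\sa_\mu\la^{5/2}\big|\le C\la^{5/2+\theta}\qquad\text{for }0<\la\le1 .
\]
\end{theorem}

Earlier rigorous work on these Hessians concerns the limit $N\to\infty$. Xu and Zeng \cite{XZ} proved the spectral prediction of \cite{FLD20} above the Larkin mass, using the complexity computed in \cite{BBM}. Ben Arous and Kivimae \cite{BK1,BK2} obtained the free energy and the region of replica symmetry breaking. For spherical spin glasses, Sellke \cite{Se} related marginal stability to full replica symmetry breaking. At fixed $N$, the geometry of the minimizer of models like \eqref{eq:em} is studied in \cite{DEHP}. In physics, the quartic law was derived for pinned chains \cite{AR94,Fo02,GC03}, and it was observed numerically in Heisenberg spin glasses \cite{BMPP} and in structural glasses \cite{LB21}. Its relation to replica symmetry breaking is still being investigated \cite{PLD}.

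\subsection*{Ideas of the proof, contributions and limitations}
The matrix $\cM$ is a random Schr\"odinger operator whose potential depends on all of the disorder through $u^*$. We describe its law by a Kac--Rice formula that retains the indicator of being the global minimum. Such indicators appear in \cite{AW08}. For the elastic manifold, the normalization by $\det A$ is the one in \cite{FLRT}, and it reflects the statistical tilt symmetry \cite{SVBO}. Adding a nonnegative function that vanishes at $u^*$ preserves the indicator. This gives bounds of Wegner type \cite{We81} which multiply over sites, although the sites are not independent.

The main new step is in Section \ref{se:loc}. A direct Wegner bound says that a box of side $\ell$ has an eigenvalue below $\la$ with probability $O(\ell^d\la)$. Localization requires this probability to be small for $\la\gg\ell^{-2}$, so the bound just fails for $d=2$. We show that in a recurrent lattice such an eigenvalue forces many diagonal entries of the Green function to be large. This is an argument of Mermin--Wagner type; see \cite{DHKS} for a related use of recurrence. We then sum a self-avoiding expansion by the fractional moment method \cite{AM93}.

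The exponent $5/2$ has the origin identified in \cite{IKP87,GC03}. The function $\sigma\rho^2/2+\beta\rho^3/6+q\rho^4/24$ is nonnegative exactly when $\beta^2\le3q\sigma$, and the Kac--Rice determinant contributes a further factor $\sigma$. We justify this computation for the exact effective potential of one site, in which all other sites are allowed to rearrange.

We do not know whether \eqref{eq:loc} holds in this generality for $d\ge3$. We obtain the integrated density of states and not its derivative, and we do not prove Anderson localization at positive energies. For spins in a pure random field we prove only Theorem \ref{th:loc}.

Section \ref{se:palm} describes the disorder seen from $u^*$, and Section \ref{se:loc} proves Theorem \ref{th:loc}. Section \ref{se:site} analyzes one site. Theorems \ref{th:quartic} and \ref{th:em} are proved in Sections \ref{se:count} and \ref{se:em}.

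\section{The disorder seen from the global minimum}\label{se:palm}
Let $\mathbb B=\R^N$ for \eqref{eq:em} and $\mathbb B=\{z\in\R^N:|z|\le\pi\}$ for \eqref{eq:spin}. For $s\in\mathbb B^\Omega$ put
\[
Q(s)=\cH(u^*+s)-\cH(u^*).
\]
On the sphere, $u_x^*+s_x$ denotes the point with normal coordinates $s_x$ about $u^*_x$, in a measurably chosen orthonormal frame. Thus $Q\ge0$ and $\cM=\nabla^2Q(0)$. We perturb $Q$ by functions built from
\begin{align*}
\phi(z)&=r^2(1-e^{-|z|^2/2r^2}),&\sw(z)&=ze^{-|z|^2/2r^2}&&\text{for \eqref{eq:em}},\\
\phi(z)&=1-\cos|z|,&\sw(z)&=z\sin|z|/|z|&&\text{for \eqref{eq:spin}},
\end{align*}
where $r$ is a large constant. On $\mathbb B$, the function $\phi$ increases with $|z|$, and
\[
\phi(z)=\tfrac12|z|^2+O(|z|^4),\qquad\phi(z)\asymp|z|^2\wedge1,\qquad\sw(z)=z(1+O(|z|^2)),\qquad|\sw(z)|\le C(|z|\wedge1).
\]
Let $\cV$ be the span of $\phi$, $\phi^2$ and the functions $p\circ\sw$, where $p$ is a traceless quadratic form or a cubic form. For spins without Assumption II, let $\cV=\R\phi$.

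\begin{proposition}\label{pr:palm}
Almost surely $u^*$ is unique and $\cM>0$. One can write $Q(s)=Q^b(s)+\sum_x\zeta_x(s_x)$, where $b$ is a random parameter and $\zeta_x\in\cV$, so that the following hold.
\begin{enumerate}
\item[(i)] Regard $Q$ and $\cM$ as functions of $\omega=(b,\zeta)$, and let $\cS=\{\omega:Q\ge0\}$. For a fixed Euclidean norm on $\cV$ and a finite measure $\mathfrak m$, the law of $\omega$ is
\begin{equation}\label{eq:law}
\det\cM\;\one_{\cS}\;\mathfrak m(\dd b)\prod_xe^{-\|\zeta_x\|^2/2}\dd\zeta_x .
\end{equation}
\item[(ii)] $Q$ is a sum of site terms $Q_x(s_x)$ and edge terms $Q_{xy}(s_x,s_y)$, each vanishing with its gradient at $0$. For $|s_x|,|s_y|\le1$, the derivatives of $Q_{xy}$ of orders $2$ to $5$ are bounded by a constant $t_1$.
\item[(iii)] Let $K_x=1+\max_{2\le k\le5}\sup_{|z|\le1}\|\nabla^kQ_x(z)\|$. For all $p\ge1$ and $Y\subset\Omega$,
\begin{equation}\label{eq:tails}
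\E e^{K_x}\le C,\qquad\E\exp\Big(p\sum_{x\in Y}\|\zeta_x\|\Big)\le C_p^{|Y|}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
Part (ii) follows by subtracting from each term of $\cH$ its affine part at $u^*$.

\emph{Spin systems.} Modulo constants, $V_x$ is a standard Gaussian vector in a finite-dimensional space of polynomials with a rotation-invariant norm. This space contains the linear functions. The minimum of $\cH$ is concave in the random field, hence differentiable almost everywhere, and this gives uniqueness. Sard's theorem gives nondegeneracy. Let $p_u$ be the density of $\nabla\cH(u)$ at $0$. For $X\ge0$, the Kac--Rice formula \cite[Chapter 6]{AW09} reads
\[
\E X(u^*,V)=\int p_u\,\E\big[X(u,V)\det\nabla^2\cH(u)\,\one\{\cH\ge\cH(u)\}\,\big|\,\nabla\cH(u)=0\big]\dd u .
\]
In normal coordinates at $u_x$, the elements of $\cV$ are polynomials in our space with zero gradient at $u_x$. Hence the orthogonal projection $\zeta_x$ of $V_x$ onto $\cV$ is independent of $\nabla\cH(u)$. Let $b$ consist of $u$ and the remaining components of $V$. This gives (i). Part (iii) holds because $\|\zeta_x\|+K_x\le C(1+\|V_x\|)$.

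\emph{Elastic manifold.} Let $\P_0$ be the law of $V=(V_x)$. For fixed $u$, the field $\tau_uV=(V_x(u_x+\cdot)-V_x(u_x))_x$ also has law $\P_0$. Put
\[
Q_V(s)=\tfrac12\langle s,As\rangle+\sum_x\big(V_x(s_x)-\langle\nabla V_x(0),s_x\rangle\big),\qquad\cM_V=\nabla^2Q_V(0).
\]
Then $Q=Q_{\tau_{u^*}V}$. We claim that for every positive definite $n\times n$ matrix $A$, the law of $\tau_{u^*}V$ is
\begin{equation}\label{eq:palm}
\Q_A(\dd V)=(\det A)^{-N}\det\cM_V\,\one\{Q_V\ge0\}\,\P_0(\dd V).
\end{equation}
Almost surely $V_x(z)=o(|z|^2)$ at infinity \cite[Proposition 2.1]{XZ}. So $\cH-\langle f,\cdot\rangle$ has a minimizer $u(f)$ for every $f$, which is unique for almost every $f$ by concavity. The substitution $u=A^{-1}f+u'$ turns this function, up to a constant, into the Hamiltonian with disorder $\tau_{A^{-1}f}V$. Hence neither the probability of uniqueness nor the law of $\tau_{u(f)}V$ depends on $f$. A point $u$ is a minimizer if and only if $\nabla\cH(u)=f$ and $Q_{\tau_uV}\ge0$. For a probability density $\varrho$, the area formula therefore gives
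\[
\int\varrho(f)X(\tau_{u(f)}V)\,\dd f=\int\varrho\big(Au+\nabla(\tau_uV)(0)\big)X(\tau_uV)\det\cM_{\tau_uV}\one\{Q_{\tau_uV}\ge0\}\,\dd u .
\]
Take expectations, replace $\tau_uV$ by $V$ on the right, and integrate over $u$. This proves \eqref{eq:palm}.

Since $\nu\neq0$, the spectral measure of $V_x$ dominates a multiple of a Gaussian density. So the Cameron--Martin space of $V_x$ contains $f-f(0)$ whenever $\int|\hat f(k)|^2e^{C|k|^2}\dd k<\infty$. It thus contains $\cV$ when $r$ is large. Splitting off the component in $\cV$ gives (i).

For (iii), note that $\{Q_V\ge0\}$ is a countable intersection of half-spaces, on which $\det\cM_V$ is log-concave. By Pr\'ekopa's theorem \cite{Pr73}, any finite family of orthonormal Gaussian coordinates has, under $\Q_A$, a log-concave density with respect to the standard Gaussian measure. Such measures satisfy the Gaussian logarithmic Sobolev inequality \cite{BL00}. Hence every Lipschitz function $f$ of these coordinates satisfies
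\begin{equation}\label{eq:conc}
\E_{\Q_A}\exp(f-\E_{\Q_A}f)\le\exp(\mathrm{Lip}(f)^2/2).
\end{equation}
Let $m_*$ be the supremum of $\E_{\Q_A}\xi$ over linear functionals $\xi$ of $V_0$ with variance one under $\P_0$. It is finite because the density in \eqref{eq:palm} lies in $L^2(\P_0)$. Apply the entropy inequality to a multiple of the sum of the translates of $\xi$, and then Jensen's inequality. This gives
\[
\tfrac12nm_*^2\le\E\log\det\cM-N\log\det A\le nN\log\big(C(1+m_*)\big)-N\log\det A .
\]
The matrix-tree theorem gives $\det A\ge\mu t^{n-1}\ge e^{-Cn}$, so $m_*\le C$. The second bound in \eqref{eq:tails} now follows from \eqref{eq:conc}. Also, each partial derivative of $V_x$ of order $2$ to $6$ at a given point has $L^p(\Q_A)$ norm at most $C\sqrt p$. By the Sobolev and Minkowski inequalities, so does $K_x$. This gives the first bound.
\end{proof}

Sections \ref{se:loc} to \ref{se:count} use nothing about the models except Proposition \ref{pr:palm}. For $h=(h_x)\in\cV^\Omega$ we write $\omega+h=(b,\zeta+h)$. For $\Lambda\subset\Omega$, let $\cM_\Lambda$ be the principal submatrix on $\Lambda$ and $G^\Lambda$ its inverse, extended by zero. The matrix $G^\Lambda$ increases with $\Lambda$ as a quadratic form.

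\begin{lemma}\label{le:shift}
(a) Let $h_x\ge0$ for all $x$, and let $\cS_+=\cS\cap\{\cM>0\}$. For $X\ge0$,
\[
\E X(\omega)\le\E\Big[X(\omega)\frac{\det\cM(\omega+h)}{\det\cM(\omega)}\Big]\le\E\Big[(X\one_{\cS_+})(\omega-h)\,e^{\sum_x\|h_x\|\|\zeta_x\|}\Big].
\]
(b) For $0\le m\le1$ and $Y\subset\Omega$, we have $\E[\det(\cM+m\one_Y)/\det\cM]\le e^{Cm|Y|}$.

(c) If $\Lambda_1,\dots,\Lambda_k$ are disjoint and $x_j\in\Lambda_j$, then $\E\prod_{j}\|G^{\Lambda_j}_{x_jx_j}\|^{3/2}\le C^k$.
\end{lemma}

\begin{proof}
The first inequality in (a) holds since $\cM(\omega+h)\ge\cM(\omega)$. For the second, translate $\zeta$ by $h$ in \eqref{eq:law}, and note that $\omega-h\in\cS$ implies $\omega\in\cS$. For (b), take $h_x=m\phi$ on $Y$, and use \eqref{eq:tails} with Jensen's inequality.

For (c), put $\Omega_j=\Omega\setminus\{x_1,\dots,x_{j-1}\}$ and $S_j=(G^{\Omega_j}_{x_jx_j})^{-1}$. Let $\sigma_j$ be the least eigenvalue of $S_j$. Then $\|G^{\Lambda_j}_{x_jx_j}\|\le1/\sigma_j$ and $\det\cM=\det\cM_{\Omega_{k+1}}\prod_j\det S_j$. Take $h_{x_j}=\alpha_j\phi$ with $\alpha_j\in[1,2]$. Adding $h$ raises $S_j$ by at least the identity, so the ratio of determinants in (a) is at least $\prod_j\sigma_j^{-1}$. With $X=\prod_j\sigma_j^{-1/2}$ we get
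\[
\E\prod_j\sigma_j^{-3/2}\le\E\Big[e^{C\sum_j\|\zeta_{x_j}\|}\prod_j\big(\sigma_j^{-1/2}\one\{\cM_{\Omega_j}>0\}\big)(\omega-h)\Big].
\]
The $j$th factor does not depend on $\alpha_1,\dots,\alpha_{j-1}$, and $\sigma_j(\omega-h)$ is affine in $\alpha_j$ with slope $-1$. Integrate over $\alpha_1,\alpha_2,\dots$ in this order. Each integral is at most $2$, and \eqref{eq:tails} finishes the proof.
\end{proof}

\section{Localization in dimensions one and two}\label{se:loc}
For a real function $\eta$ on $\Omega$ and a vector $f$, we have the identity
\begin{equation}\label{eq:ims}
\langle\eta f,\cM\eta f\rangle-\langle\eta^2f,\cM f\rangle=-\sum_{\langle yz\rangle}(\eta_y-\eta_z)^2\langle f_y,\cM_{yz}f_z\rangle,
\end{equation}
where $\|\cM_{yz}\|\le t_1$. We will choose large constants $K$, $\tau$ and $\ell$, in this order, and we put $m=K/\ell^2\le1$. If $L<3\ell$, then \eqref{eq:loc} follows from Lemma \ref{le:shift}(c) and $\|G_{xy}\|^2\le\|G_{xx}\|\|G_{yy}\|$. So assume $L\ge3\ell$.

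Partition $\Omega$ into rectangular cells $C_j$ with sides between $\ell$ and $2\ell$. The indices $j$ form a coarse torus, with sup-distance $|i-j|$. Let $B_j=\bigcup_{|i-j|\le1}C_i$, and call $j$ \emph{bad} if $\cM_{B_j}$ has an eigenvalue below $m$. The next lemma is the step that uses recurrence.

\begin{lemma}\label{le:bad}
Let $d\le2$ and $\ell\ge\ell_0(K,\tau)$. If $B_{j_1},\dots,B_{j_k}$ are disjoint, then
\[
\P(j_1,\dots,j_k\text{ are all bad})\le(CK\tau^{-1/2})^k,
\]
where $C$ does not depend on $K,\tau,\ell$.
\end{lemma}

\begin{proof}
Since $\mathbb Z^d$ is recurrent, there is a finitely supported $\eta$ with $\eta_0=1$ and $\tau t_1\|\nabla\eta\|_2^2\le\frac14$. Take $\ell$ larger than the diameter of its support, and so large that $\tau m\|\eta\|_2^2\le\frac14$.

Let $j$ be bad, and let $\varphi$ be a unit eigenvector of $\cM_{B_j}$ with eigenvalue below $m$. Put $g_x=\|G^{B_j}_{xx}\|$. By the Cauchy--Schwarz inequality, every $f$ supported in $B_j$ satisfies
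\begin{equation}\label{eq:point}
|f_x|^2\le g_x\langle f,\cM f\rangle .
\end{equation}
Apply this to $f^x=\eta_{\cdot-x}\,\varphi$, which equals $\varphi_x$ at $x$. Summing over $x$ and using \eqref{eq:ims}, we obtain
\[
\sum_{x:\,g_x\le\tau}|\varphi_x|^2\le\tau\sum_{x\in\Omega}\langle f^x,\cM f^x\rangle\le\tau\big(m\|\eta\|_2^2+t_1\|\nabla\eta\|_2^2\big)\le\frac12 .
\]
On the other hand, \eqref{eq:point} with $f=\varphi$ gives $|\varphi_x|^2\le mg_x$. Hence
\[
\frac12\le\sum_{x:\,g_x>\tau}|\varphi_x|^2\le m\tau^{-1/2}\sum_{x\in B_j}g_x^{3/2}.
\]
Multiply these inequalities over the $k$ boxes, expand the product and apply Lemma \ref{le:shift}(c). Since $m|B_j|\le36K$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:loc}]
Let $\cL$ be the set of indices within distance one of a bad index. Suppose $k$ given distinct indices lie in $\cL$, and choose a nearby bad index for each. There are at most $9^k$ choices. At least $k/225$ of the chosen indices have disjoint boxes. For large $\tau$, Lemma \ref{le:bad} gives
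\begin{equation}\label{eq:lifted}
\P(j_1,\dots,j_k\in\cL)\le9^k(CK\tau^{-1/2})^{k/225}.
\end{equation}

Let $P_j$ be the projection onto $C_j$. For a set $I$ of indices put $\cM[I]=\cM+m\sum_{j\in I}P_j$ and $G[I]=\cM[I]^{-1}$. The restriction of $\cM[\cL]$ to every $B_j$ is at least $m$. Choose functions $\eta_j$ supported in $B_j$ with $\sum_j\eta_j^2=1$ and $|\nabla\eta_j|\le C/\ell$. Summing \eqref{eq:ims} over $j$ gives $\cM[\cL]\ge m-C\ell^{-2}$.

We now use the Combes--Thomas argument \cite{CT73}. Conjugating $\cM[\cL]$ by $\exp(\operatorname{dist}(\cdot,C_j)/\ell)$ changes its symmetric part by at most $2dt_1(\cosh(1/\ell)-1)\le C\ell^{-2}$. Fix $K$ so large that this symmetric part is at least $m/4$. Then
\begin{equation}\label{eq:ct}
\|P_iG[\cL]P_j\|\le\frac{4e}{m}\,e^{-|i-j|}.
\end{equation}

For $I\subset\cL$ and $j\in\cL\setminus I$, the resolvent identity gives
\[
G[I]=G[\cL]+m\sum_{i\in\cL\setminus I}G[\cL]P_iG[I],\qquad P_jG[I]=\Xi_{I,j}P_jG[I\cup\{j\}],
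\]
where $\Xi_{I,j}=1+mP_jG[I]P_j$. Since $\Xi_{I,j}\ge1$,
\[
\|\Xi_{I,j}\|\le\det\Xi_{I,j}=\frac{\det\cM[I\cup\{j\}]}{\det\cM[I]}.
\]
Iterate the two identities, starting from $G=G[\emptyset]$. The iteration terminates, each index is visited at most once, and the determinants telescope. By \eqref{eq:ct},
\[
\|P_iGP_{i'}\|\le\frac1m\sum_{k\ge0}(4e)^{k+1}\sum_{j_1,\dots,j_k\in\cL\text{ distinct}}e^{-|i-j_1|-\dots-|j_k-i'|}\,\frac{\det\cM[\{j_1,\dots,j_k\}]}{\det\cM}.
\]
For fixed $j_1,\dots,j_k$, the last ratio has expectation at most $e^{CKk}$ by Lemma \ref{le:shift}(b). Take square roots term by term, and apply the Cauchy--Schwarz inequality with \eqref{eq:lifted}. We obtain
\[
\E\|P_iGP_{i'}\|^{1/2}\le Cm^{-1/2}e^{-|i-i'|/4}\sum_{k\ge0}\big(C_K\tau^{-1/900}\big)^k,
\]
where $C_K$ does not depend on $\tau$ or $\ell$. Choose $\tau$ so that the series converges, and then choose $\ell$.
\end{proof}

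\section{The effective potential of one site}\label{se:site}
In this section and the next, $d$ is arbitrary. We assume \eqref{eq:loc} and, for spins, Assumption II. Fix a site and call it $0$. All estimates are uniform in this choice, and all perturbations are added at $0$ unless stated otherwise.

Consider any $\omega$, not necessarily in $\cS$, such that $\cM^\circ=\cM_{\Omega\setminus\{0\}}>0$. Put $G^\circ=G^{\Omega\setminus\{0\}}$. For $z\in\R^N$, let $\Psi z$ be the vector that equals $z$ at $0$ and satisfies $\cM\Psi z=0$ elsewhere. Put $S=\Psi^\T\cM\Psi$. Then $\det\cM=\det\cM^\circ\det S$. If $\cM>0$, then
\begin{equation}\label{eq:schur}
G=G^\circ+\Psi S^{-1}\Psi^\T,\qquad G_{00}=S^{-1},\qquad\Psi_y=G_{y0}S,\qquad0<S\le\cM_{00}\le CK_0 .
\end{equation}
Let $\sigma\le\sigma+g_2\le\dots\le\sigma+g_N$ be the eigenvalues of $S$, with $g_2=\infty$ if $N=1$. Let $e$ be a unit eigenvector for $\sigma$, chosen as a measurable function of the traceless part of $S$. Define
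\[
\psi=\Psi e,\qquad\beta=\nabla^3Q(0)[\psi,\psi,\psi],\qquad F(z)=\inf\{Q(s):s_0=z\}.
\]
We call $F$ the \emph{effective potential}. Note that $\omega\in\cS$ if and only if $F\ge0$.

Two variables measure regularity. The first is
\[
Z=\exp\|\zeta_0\|+\sum_yK_y(|\psi_y|\wedge2).
\]
Put $a=2d+2$ and $\langle y\rangle=1+|y|$. The second variable $T$ is the least positive integer, possibly infinite, with the following two properties. First,
\[
g_2\ge1/T,\qquad\sum_y\|\Psi_y\|\le T,\qquad\|G^\circ_{yy}\|\le T\langle y\rangle^a\quad\text{for all }y.
\]
Second, there is a quartic form $P_4$ such that the polynomial
\[
P(z)=\tfrac12\langle z,Sz\rangle+\tfrac16\nabla^3Q(0)[\Psi z,\Psi z,\Psi z]+P_4(z)
\]
has coefficients bounded by $T$, and $|F(z)-P(z)|\le T|z|^5$ for $|z|\le1/T$.

Suppose that $h\in\cV$ has no traceless quadratic part and $\|h\|\le C$. Adding $h$ replaces $F$ by $F+h$. It leaves $G^\circ,\Psi,e,\psi$ and the $g_j$ unchanged, and it changes $Z$ and $T$ by bounded factors. We use this repeatedly.

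\begin{lemma}\label{le:reg}
We have $\E Z^p\le C_p$ for all $p\ge1$, and $\P(T>r)\le Cr^{-c}$.
\end{lemma}

\begin{proof}
By \eqref{eq:schur}, $|\psi_y|\le CK_0\|G_{y0}\|$. By \eqref{eq:loc} and \eqref{eq:tails}, the $y$th summand of $Z$ has $L^p$ norm at most $C_pe^{-c|y|/2p}$. This proves the first claim.

Next apply Lemma \ref{le:shift}(a) with $h=\phi+p\circ\sw$. Average over traceless quadratic forms $p$ in a small ball, on which $h\ge0$. By the Weyl integration formula, the set of $p$ for which $g_2(\omega-h)\le\delta$ has measure at most $CK_0^C\delta$. Hence $\P(g_2\le\delta)\le C\delta$.

Let $\mathsf d_y=\inf\{Q(s)/\phi(s_y):s_y\ne0\}$. Subtracting $\alpha\phi$ at $y$ lowers $\mathsf d_y$ by $\alpha$. Averaging Lemma \ref{le:shift}(a) over $\alpha\in[0,1]$ gives $\P(\mathsf d_y\le\delta)\le C\delta$. With $c$ from \eqref{eq:loc}, the variable
\[
T_0=\sum_y\langle y\rangle^{-a}\Big(K_y+\mathsf d_y^{-1}+\sum_{y'}e^{c|y-y'|}\|G_{yy'}\|\Big)
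\]
therefore satisfies $\E T_0^{1/2}\le C$. Write $X\prec Y$ for $X\le CT_0^CY$. It suffices to show that $T\prec1+1/g_2$.

By \eqref{eq:schur}, $\|\Psi_y\|\prec e^{-c|y|}$ and $\|G^\circ_{yy'}\|\prec\langle y\rangle^ae^{-c|y-y'|}$. It remains to expand $F$. Let $0<|z|\le(CT_0)^{-C}$ with $C$ large, and put
\[
s(z)=\Psi z-\tfrac12G^\circ\,\nabla^3Q(0)[\Psi z,\Psi z,\cdot\,].
\]
We have $s(z)_0=z$, and the coefficients of the polynomial $s(z)_y$ are $\prec e^{-c'|y|}$ for some $c'>0$. For $y\neq0$, the terms of order one and two in $\nabla_yQ(s(z))$ cancel. After decreasing $c'$, this gives $|\nabla_yQ(s(z))|\prec|z|^3e^{-c'|y|}$. The derivatives of $z\mapsto Q(s(z))$ of order at most five are $\prec1$. So its Taylor polynomial $P$ of degree four satisfies $|Q(s(z))-P(z)|\prec|z|^5$. This polynomial has the required form because $\Psi^\T\cM G^\circ=0$.

Let $\hat s$ be the restriction of $s(z)$ to the ball of radius $r=\lceil C\log(1/|z|)\rceil$ about $0$. Let $B$ be the ball of radius $r+1$. For $C$ large, $|Q(\hat s)-P(z)|\prec|z|^5$. Away from the site $0$, the gradient $\nabla Q(\hat s)$ is supported in $B$ and has norm $\prec|z|^3$. As $F(z)\le Q(\hat s)$, we only need a lower bound on $F$.

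Take any $s$ with $s_0=z$ and $Q(s)\le Q(\hat s)$. For $y\in B$ we have $\phi(s_y)\le Q(s)/\mathsf d_y\prec r^a|z|^2$. Hence $|s_y|,|\hat s_y|\le\frac14$ on $B$. Put $v=s-\hat s$, so that $v_0=0$. For each site or edge term $\mathsf q$ of $Q$, consider
\[
\mathsf q(\hat s+v)-\mathsf q(\hat s)-\langle\nabla\mathsf q(\hat s),v\rangle-\mathsf q(v).
\]
This vanishes if $\mathsf q$ does not involve the ball of radius $r$. Otherwise it equals
\[
\int_0^1(1-\alpha)\big(\nabla^2\mathsf q(\hat s+\alpha v)-\nabla^2\mathsf q(\alpha v)\big)[v,v]\,\dd\alpha,
\]
and all sites involved lie in $B$. Summing over the terms, and writing $\|v\|_B$ for the $\ell^2(B)$ norm, we find
\[
Q(s)\ge Q(\hat s)+Q(v)-CT_0^C\big(|z|^3\|v\|_B+|z|\|v\|_B^2\big).
\]
Averaging $Q(v)\ge\mathsf d_y\phi(v_y)$ over $y\in B$ gives $Q(v)\ge cT_0^{-1}r^{-a-d}\|v\|_B^2$. Therefore $Q(\hat s)-Q(s)\prec r^C|z|^6\prec|z|^5$. Together with $F(0)=0$, this completes the proof.
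\end{proof}

We now parametrize configurations by $\sigma$ and $\beta$. Put $\phi_e=\frac16\langle e,\sw\rangle^3$ and $\cZ=\{\omega:\sigma=\beta=0\}$. Every $\omega$ can be written uniquely as
\[
\omega=U+\sigma\phi+\beta\phi_e,\qquad U\in\cZ .
\]
Fix $U\in\cZ$ with effective potential $F$, and define
\[
F_{\sigma,\beta}=F+\sigma\phi+\beta\phi_e,\qquad I(\sigma)=\{\beta:F_{\sigma,\beta}\ge0\},\qquad\kappa=\inf_{z\neq0}\frac{F(z)}{\phi(z)^2}.
\]
The set $I(\sigma)$ is an interval, possibly empty.

Suppose that $T(U)\le\Gamma$, where $\Gamma$ exceeds a large constant. Write $z=\rho e+z'$ with $z'\perp e$. Since $U\in\cZ$, the cubic part of $P$ is $\rho^2\langle\mathsf b,z'\rangle+O(\Gamma|z||z'|^2)$ for some $\mathsf b\perp e$. The restriction $S_\perp$ of $S$ to $e^\perp$ is at least $1/\Gamma$. Put
\[
q=24P_4(e)-12\langle\mathsf b,S_\perp^{-1}\mathsf b\rangle,\qquad z_\rho=\rho e-\rho^2S_\perp^{-1}\mathsf b,\qquad f(\rho)=\frac\sigma2\rho^2+\frac\beta6\rho^3+\frac q{24}\rho^4 .
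\]
Completing the square gives
\[
F(z)=\tfrac q{24}\rho^4+\tfrac12\langle z-z_\rho,S(z-z_\rho)\rangle+O\big(\Gamma^C(|\rho|^5+|\rho|^3|z-z_\rho|+|z||z-z_\rho|^2)\big).
\]
The quadratic term absorbs the last two errors, at the price of enlarging the first. Also $\phi(z)\ge\phi(\rho e)$ and $\phi_e(z)=\frac16\rho^3(1+O(|z|^2))$. So there is $C_1$ such that $|q|\le\Gamma^{C_1}$ and, for $|z|\le\Gamma^{-C_1}$, $0\le\sigma\le1$ and $|\beta|\le1$,
\begin{equation}\label{eq:cusp}
F_{\sigma,\beta}(z)\ge f(\rho)-\Gamma^{C_1}(|\rho|^5+\sigma\rho^4),\qquad F_{\sigma,\beta}(z_\rho)\le f(\rho)+\Gamma^{C_1}(|\rho|^5+\sigma\rho^4).
\end{equation}

\begin{lemma}\label{le:cusp}
There are constants $C_2$ and $C_3>4C_2$ with the following property. Let $\Gamma\ge C_3$, $T(U)\le\Gamma$, $|\kappa|\ge1/\Gamma$ and $0<\sigma\le\Gamma^{-C_3}$. If $\kappa>0$, then $q\ge6\kappa$ and the endpoints of $I(\sigma)$ are $\pm\sqrt{3q\sigma}\,(1+O(\Gamma^{C_2}\sqrt\sigma))$. If $\kappa<0$, then $I(\sigma)$ does not meet $[-\Gamma^{-C_3},\Gamma^{-C_3}]$.
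\end{lemma}

\begin{proof}
We take $C_2$ large compared with $C_1$, and $C_3$ large compared with $C_2$.

Let $\kappa>0$. Then $0\in I(\sigma)$. By \eqref{eq:cusp}, $F(z_\rho)/\phi(z_\rho)^2\to q/6$ as $\rho\to0$, so $q\ge6\kappa$. Put $\delta=\Gamma^{C_2}\sqrt\sigma$, and note that
\[
f(\rho)=\frac{q\rho^2}{24}\Big(\rho+\frac{2\beta}q\Big)^2+\frac{\rho^2}2\Big(\sigma-\frac{\beta^2}{3q}\Big).
\]
Suppose $\beta^2=3q\sigma(1\pm\delta)$. For $|\rho|\le C\Gamma|\beta|$, the error in \eqref{eq:cusp} is at most $\Gamma^C\rho^2\sigma^{3/2}\le\rho^2\sigma\delta/4$. With the plus sign, take $\rho=-2\beta/q$. Then $F_{\sigma,\beta}(z_\rho)<0$, so $\beta\notin I(\sigma)$. With the minus sign, $f(\rho)\ge\rho^2\sigma\delta/2$, so $F_{\sigma,\beta}(z)\ge0$ for $|z|\le C\Gamma|\beta|$. For larger $z$,
\[
|\beta\phi_e(z)|\le\frac{C|\beta|\phi(z)^2}{|z|\wedge1}\le\frac{\phi(z)^2}\Gamma\le F(z).
\]
Hence $\beta\in I(\sigma)$, which proves the first claim.

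Let $\kappa<0$ and $|\beta|\le\Gamma^{-C_3}$. Choose $z\ne0$ with $F(z)\le-\phi(z)^2/2\Gamma$. If $|z|\ge\Gamma^{-C_2}$, then $F_{\sigma,\beta}(z)<0$. Otherwise the first inequality in \eqref{eq:cusp}, with $\sigma=\beta=0$, forces $q\le-c/\Gamma$. The second then gives $F_{\sigma,\beta}(z_\rho)<0$ at $\rho=\Gamma^{-C_2}$.
\end{proof}

To assign a soft mode to the sites where it is largest, we use the weights
\[
\chi_x(v)=\frac{(2|v_x|-\|v\|_\infty)_+}{\sum_y(2|v_y|-\|v\|_\infty)_+}.
\]
They are scale invariant and sum to one. Moreover $\chi_0(\psi)>0$ exactly when $\|\psi\|_\infty<2$. Let
\[
\mathcal A_\la=\{\|\psi\|_\infty<2,\ \sigma\le\la\|\psi\|^2\}.
\]

\begin{proposition}\label{pr:site}
There is $\sa_0\in[0,C]$ such that for $\la\le c$ and $r\ge1$,
\begin{align}
\P(\mathcal A_\la,\ T>r)&\le C\la^3+C\la^{5/2}r^{-c},\label{eq:sa}\\
\E[\chi_0(\psi)\one_{\mathcal A_\la}]&=\sa_0\la^{5/2}+O(\la^{5/2+c}),\label{eq:sb}\\
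\E[\|\psi\|^{-2}\one\{\sigma\le\la\}]&\ge c\la^{5/2}.\label{eq:sc}
\end{align}
\end{proposition}

\begin{proof}
\emph{Step 1: disintegration.} Fix everything except $\zeta_0$, and fix the traceless quadratic part of $\zeta_0$. Then $e$ and $\psi$ are fixed, and $\sigma,\beta$ are affine coordinates on the remaining space. Since $\det\cM=\det\cM^\circ\,\sigma\prod_{j\ge2}(\sigma+g_j)$, formula \eqref{eq:law} becomes
\begin{equation}\label{eq:dis}
\E X=\int_{\cZ}\Pi(\dd U)\int_0^\infty\sigma\,\dd\sigma\int_{I(\sigma)}J\,X(U+\sigma\phi+\beta\phi_e)\,\dd\beta .
\end{equation}
Here, with $\zeta_0=\zeta_0(U)$,
\[
J=\exp\Big(\tfrac12\|\zeta_0\|^2-\tfrac12\|\zeta_0+\sigma\phi+\beta\phi_e\|^2\Big)\prod_{j\ge2}(1+\sigma/g_j).
\]
The measure $\Pi$ has density $\exp(-\|\zeta_0\|^2/2)$ with respect to a measure that is invariant under adding multiples of $\phi^2$.

Let $\cZ_1=\{U\in\cZ:U+\phi\in\cS\}$ and $\Pi_1=\one_{\cZ_1}\prod_{j\ge2}(1+1/g_j)\,\Pi$. Choose $c_0\le1$ with $c_0|\phi_e|\le\phi/2$. If $U\in\cZ_1$, $\sigma\in[2,3]$ and $|\beta|\le c_0$, then $\beta\in I(\sigma)$ and $J\ge cZ^{-C}\prod_{j\ge2}(1+1/g_j)$. Restrict \eqref{eq:dis} to this region and use Lemma \ref{le:reg}. This gives
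\begin{equation}\label{eq:pi}
\int Z^p\,\dd\Pi_1\le C_p,\qquad\Pi_1(T>r)\le Cr^{-c}.
\end{equation}
Adding $\alpha\phi^2$, with $\alpha\in[0,1]$, maps $\cZ_1$ into itself and raises $\kappa$ by $\alpha$. It multiplies the density of $\Pi_1$ by at least $cZ^{-C}$. Hence
\[
\Pi_1(|\kappa|\le\delta)\le C\int Z^C\int_0^1\one\{|\kappa-\alpha|\le\delta\}\,\dd\alpha\,\dd\Pi_1\le C\delta .
\]
So $\Gamma=C_3+T+Z+1/|\kappa|$ satisfies $\Pi_1(\Gamma>r)\le Cr^{-c}$.

\emph{Step 2: upper bound.} If $\|\psi\|_\infty<2$, then $\|\psi\|^2\le2Z$ and
\begin{equation}\label{eq:test}
Q(\rho\psi)\le\tfrac12\sigma\rho^2+\tfrac16\beta\rho^3+CZ\rho^4\qquad\text{for }|\rho|\le\tfrac12 .
\end{equation}
On $\cS$ we have $\sigma\le CZ$, and the choice $\rho=\pm c\sqrt{\sigma/Z}$ gives $|\beta|\le C\sqrt{\sigma Z}$. Thus $\sigma\le2\la Z$ and $|\beta|\le C\sqrt\la\,Z$ on $\mathcal A_\la\cap\cS$.

The event $Z>\la^{-1/4}$ has probability at most $C\la^3$. On the rest of $\mathcal A_\la\cap\cS$ we have $\sigma\le\frac12$ and $|\beta|\le C\la^{1/4}\le c_0$. There $U\in\cZ_1$, $Z(\omega)\asymp Z(U)$ and $J\le CZ^C\prod_{j\ge2}(1+1/g_j)$. For any measurable $\mathcal Y\subset\cZ$, \eqref{eq:dis} and \eqref{eq:pi} now give
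\begin{equation}\label{eq:upper}
\P(\mathcal A_\la,\ U\in\mathcal Y)\le C\la^3+C\la^{5/2}\int_{\mathcal Y}Z^C\dd\Pi_1\le C\la^3+C\la^{5/2}\,\Pi_1(\mathcal Y)^{1/2}.
\end{equation}
Since also $T(\omega)\asymp T(U)$ on this event, \eqref{eq:sa} follows.

\emph{Step 3: asymptotics.} Fix a small $\epsilon>0$. By \eqref{eq:upper}, the set $\{\Gamma>\la^{-\epsilon}\}$ contributes $O(\la^{5/2+c})$ to \eqref{eq:sb}. On its complement Lemma \ref{le:cusp} applies. By that lemma, the part with $\kappa<0$ has $|\beta|>C\la^{1/4}$, so it contributes $O(\la^3)$. On the part with $\kappa>0$ we have $J=1+O(\la^{1/4})$ and $|I(\sigma)|=2\sqrt{3q\sigma}\,(1+O(\la^{1/4}))$. Moreover
\[
\int_0^{\la\|\psi\|^2}2\sigma\sqrt{3q\sigma}\,\dd\sigma=\frac{4\sqrt{3q}}5\,\|\psi\|^5\la^{5/2}.
\]
We therefore define
\[
\sa_0=\frac{4\sqrt3}5\int_{\{\kappa>0\}}\chi_0(\psi)\sqrt q\,\|\psi\|^5\,\dd\Pi .
\]
On $\{\kappa>0\}$ we have $\Pi\le\Pi_1$. Comparing \eqref{eq:cusp} with \eqref{eq:test} shows that $q\le CZ$ where $\chi_0(\psi)>0$. By \eqref{eq:pi}, $\sa_0\le C$, and the set $\{\Gamma>\la^{-\epsilon}\}$ contributes $O(\la^c)$ to $\sa_0$. This proves \eqref{eq:sb}.

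\emph{Step 4: lower bound.} With probability at least $\frac12$ we have $T+Z\le C$. On this event $\sigma$, $|\beta|$ and $J$ are bounded. The effective potential of $U$ is at least $-\sigma\phi-|\beta\phi_e|$ everywhere. By \eqref{eq:cusp} it is at least $-C|z|^4$ near $0$. Hence $\kappa(U)\ge-C$, and \eqref{eq:dis} gives
\[
\Pi(T+Z\le C,\ \kappa\ge-C)\ge c.
\]
Adding $(C+1)\phi^2$ and changing the constants, we get $\Pi(T+Z\le C,\ \kappa\ge1)\ge c$. On this set $\|\psi\|\le C$. For small $\sigma$, Lemma \ref{le:cusp} gives $|I(\sigma)|\ge c\sqrt\sigma$, and $J\ge c$ on $I(\sigma)$. Now \eqref{eq:sc} follows from \eqref{eq:dis}.
\end{proof}

\section{Proof of the quartic law}\label{se:count}
Write $\sigma_x,e_x,\psi^x,T_x,\sa_x$ for the quantities of Section \ref{se:site} at the site $x$. Put
\[
v^x=\sigma_x^{-1/2}\psi^x=\sigma_x^{1/2}G_{\cdot x}e_x,\qquad X(\la)=\sum_x\chi_x(v^x)\one\{\|v^x\|^2\ge1/\la\},\qquad\sa=\frac1n\sum_x\sa_x .
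\]
By \eqref{eq:sb}, $n^{-1}\E X(\la)=\sa\la^{5/2}+O(\la^{5/2+c})$. We will compare $X$ with $\sn$. It suffices to treat small $\la$.

Fix a small constant $\theta>0$, and set $\varepsilon=\la^{1-\theta}$ and $R=\lceil\log^2(1/\la)\rceil$. Call $x$ \emph{soft} if $\sigma_x\le\varepsilon$, and a \emph{peak} if in addition $\|\psi^x\|_\infty<2$. Call $x$ a \emph{defect} if at least one of the following holds:
\[
K_x>R,\qquad\sigma_x<\la^3,\qquad\sum_{|y-x|>R}\|G_{xy}\|>\la,\qquad x\text{ is a peak and }T_x>\la^{-1/20}.
\]
The first three events have probability $O(\la^3)$, by \eqref{eq:tails}, Lemma \ref{le:shift}(c) and \eqref{eq:loc}. The fourth has probability $O(\varepsilon^3+\varepsilon^{5/2}\la^c)$ by \eqref{eq:sa}. Let $\cD$ be the set of sites within distance $R^3$ of a defect. If $\theta$ is small enough, then
\begin{equation}\label{eq:defects}
\E|\cD|\le Cn\la^{5/2+2\theta}.
\end{equation}
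The following lemma is deterministic.

\begin{lemma}\label{le:count}
For small $\la$ and $\la_\pm=\la(1\pm3\la^{\theta/2})$,
\[
(1-\la^{1/4})X(\la_-)-CR^d|\cD|\le\sn(\la)\le(1+\la^{1/4})X(\la_+)+CR^d|\cD| .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the soft sites.} Let $x$ be a peak that is not a defect. By \eqref{eq:schur}, the matrix $G^\perp=G-v^x(v^x)^\T$ is positive semidefinite, and $\|G^\perp_{yy}\|\le T_x(1+|y-x|)^a+T_x^3$. Hence
\begin{equation}\label{eq:perp}
\|G^\perp_{yz}\|\le\la^{-1/4}\quad\text{for }|y-x|,|z-x|\le R^3,\qquad\qquad\sum_{|y-x|>R}|v_y^x|\le\sigma_x^{1/2}\la .
\end{equation}
In particular, there is no soft $y$ with $R<|y-x|\le R^3$. Let $\cR$ be a maximal set of non-defect peaks with mutual distances greater than $R$. These distances then exceed $R^3$.

Every soft $y\notin\cD$ lies within distance $R$ of $\cR$. Indeed, if $y$ is not a peak, then $|\psi^y_{y'}|\ge2$ for some $y'$ with $|y'-y|\le R$. Then $\|G_{y'y'}\|\ge|v^y_{y'}|^2\ge4/\sigma_y$, so $\sigma_{y'}\le\sigma_y/4$. Since $\sigma\ge\la^3$ away from defects, repeating this step reaches a peak in at most $3\log(1/\la)$ steps. So $y$ is within $R^2$ of a point of $\cR$, and hence within $R$ of it.

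\emph{Step 2: approximating $G$.} For $x\in\cR$, let $\hat v^x$ be the restriction of $v^x$ to the ball of radius $R$ about $x$. Put $G^\sharp=\sum_{x\in\cR}\hat v^x(\hat v^x)^\T$. Its nonzero eigenvalues are the numbers $\|\hat v^x\|^2$.

Let $y,z\notin\cD$. The entries of $G-G^\sharp$ with $|y-z|>2R$ are those of $G$, and their norms sum to at most $\la$ in each row. Suppose $|y-z|\le2R$. If $y$ or $z$ is within $R$ of $\cR$, then the entry has norm at most $\la^{-1/4}+1$ by \eqref{eq:perp}. Otherwise neither site is soft, $G^\sharp_{yz}=0$ and $\|G_{yz}\|\le1/\varepsilon$.

Thus $G-G^\sharp$ is the sum of a symmetric matrix of norm at most $CR^d/\varepsilon\le\la^{-1+\theta/2}$ and a symmetric matrix of rank at most $2N|\cD|$. Put $\mathsf r(\la')=\#\{x\in\cR\setminus\cD:\|\hat v^x\|^2\ge1/\la'\}$. Weyl's inequalities give
\begin{equation}\label{eq:weyl}
\mathsf r\big(\la(1-2\la^{\theta/2})\big)-C|\cD|\le\sn(\la)\le\mathsf r\big(\la(1+2\la^{\theta/2})\big)+C|\cD| .
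\end{equation}

\emph{Step 3: comparing $\mathsf r$ with $X$.} For $x\in\cR\setminus\cD$, let $Y_x=\{y:|v^x_y|^2\ge1/4\varepsilon\}$. By \eqref{eq:perp}, $Y_x$ lies within distance $R$ of $x$ and contains every soft site there. It also contains every $y$ with $\chi_y(v^x)>0$.

Let $y\in Y_x$. We have $G_{yy}=v_y^x(v^x_y)^\T+G^\perp_{yy}$, and the second term is smaller than the first by a factor $O(\la^{1/2})$. So, up to the sign of $e_y$,
\[
\sigma_y^{-1}=|v^x_y|^2(1+O(\la^{1/2})),\qquad e_y=v_y^x/|v_y^x|+O(\la^{1/2}).
\]
Insert this in $v^y_z=\sigma_y^{1/2}\big(v^x_z\langle v^x_y,e_y\rangle+G^\perp_{zy}e_y\big)$ for $|z-x|\le2R$. For the remaining $z$, use that $x$ and $y$ are not defects. We obtain $\|v^y-v^x\|_1\le\la^{1/3}\|v^x\|_\infty$, up to sign. Consequently
\[
\|v^y\|^2=\|\hat v^x\|^2(1+O(\la^{1/3})),\qquad\sum_{y\in Y_x}\chi_y(v^y)=1+O(R^{2d}\la^{1/3}).
\]

Finally, suppose that $y$ is at distance more than $R$ from $\cD$ and contributes to $X(\la_\pm)$. Then $\|\psi^y\|_\infty<2$ and $\sigma_y\le CR$, so $\|\psi^y\|^2\le CR^d$. Hence $\sigma_y\le C\la R^d\le\varepsilon$. By Step 1, $y\in Y_x$ for some $x\in\cR\setminus\cD$. The other sites contribute at most $CR^d|\cD|$ to $X(\la_\pm)$. The lemma now follows from \eqref{eq:weyl}.
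\end{proof}

\begin{proof}[Proof of Theorem \ref{th:quartic}]
For $d\le2$, the hypothesis \eqref{eq:loc} is Theorem \ref{th:loc}. Take expectations in Lemma \ref{le:count}, and use \eqref{eq:sb} and \eqref{eq:defects}. This gives \eqref{eq:quartic} with a smaller $\theta$, and $\sa\le C$.

It remains to show $\sa\ge c$. Let $\nu_x$ be the spectral measure of $\cM$ for the unit vector $e_x$ placed at $x$. Then $\int s^{-1}\nu_x(\dd s)=\sigma_x^{-1}$ and $\int s^{-2}\nu_x(\dd s)=\|\psi^x\|^2\sigma_x^{-2}$. At least half of the first integral comes from $s\le2\sigma_x$. The Cauchy--Schwarz inequality gives $\nu_x([0,2\sigma_x])\ge1/(4\|\psi^x\|^2)$. By \eqref{eq:sc},
\[
\E\,\sn(2\la)\ge\sum_x\E\,\nu_x([0,2\la])\ge cn\la^{5/2}.
\]
Compare this with \eqref{eq:quartic} as $\la\to0$.
\end{proof}

\begin{remark}
The proof also locates the soft modes. By \eqref{eq:perp}, $\langle\hat v^x,\cM\hat v^x\rangle=1+O(\la)$ for $x\in\cR$. So \eqref{eq:weyl} shows that, in mean, all but a fraction $O(\la^c)$ of the eigenvalues below $\la$ are accounted for by trial vectors with disjoint supports of radius $\lceil\log^2(1/\la)\rceil$.
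\end{remark}

\section{The elastic manifold in infinite volume}\label{se:em}
For $N\ge2$ we do not know that $u^*$ has a local limit given the disorder. We compare the measures \eqref{eq:palm} instead.

\begin{proof}[Proof of Theorem \ref{th:em}]
Let $f$ be bounded and $1$-Lipschitz. For positive definite $A$, let $\Phi(A)$ be the mean of $n^{-1}\Tr f(\cM_V)$ under $\Q_A$. By the Hoffman--Wielandt inequality, $n^{-1}\Tr f(\cM_V)$ is a $Cn^{-1/2}$-Lipschitz function of $(\nabla^2V_x(0))_x$. By \eqref{eq:conc}, it is sub-Gaussian around $\Phi(A)$ with variance parameter $C/n$.

Suppose that $0<A'\le A$, and put $\delta=n^{-1}\log(\det A/\det A')$. Both the indicator and the determinant in \eqref{eq:palm} increase when $A'$ is replaced by $A$. Therefore
\[
\Q_{A'}\le e^{Nn\delta}\,\Q_A .
\]
By the entropy inequality, replacing $\Q_A$ by $\Q_{A'}$ moves the mean of our sub-Gaussian variable by at most $C\sqrt\delta$. Replacing $A$ by $A'$ inside the trace changes it by at most $Cn^{-1}\Tr(A-A')$. Hence
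\begin{equation}\label{eq:compare}
|\Phi(A)-\Phi(A')|\le C\sqrt\delta+Cn^{-1}\Tr(A-A').
\end{equation}

Fix $\mu>0$ and an integer $\ell$. Divide $\Omega$ into cubes of side $\ell$ and $O(n\ell/L)$ single sites. Let $A'=\mu-t\Delta'$, where $\Delta'$ is the Laplacian of the graph with all edges between different parts removed. Then $\mu\le A'\le A$, and
\[
\mu\delta\le n^{-1}\Tr(A-A')\le C(1/\ell+\ell/L).
\]
The model with matrix $A'$ splits into independent finite systems, so $\Phi(A')$ converges as $L\to\infty$. Since $\ell$ is arbitrary, \eqref{eq:compare} shows that $\Phi(A)$ converges. The mean spectral measures are tight, uniformly in $\mu\le\mu_1$, because $\E\Tr\cM\le Cn$. Together with concentration, this proves convergence to a deterministic $\rho_\mu$.

Next apply \eqref{eq:compare} to $A'=\mu'-t\Delta$ with $0<\mu'<\mu$. As $L\to\infty$,
\[
\limsup\delta\le\int_{[-\pi,\pi]^d}\log\Big(1+\frac{\mu}{2t\sum_i(1-\cos k_i)}\Big)\frac{\dd k}{(2\pi)^d}.
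\]
The right side tends to $0$ with $\mu$. So $\int f\,\dd\rho_\mu$ is Cauchy as $\mu\downarrow0$, and $\rho_0$ exists.

Finally let $d\le2$. The constants in \eqref{eq:quartic} are uniform in $L$ and $\mu$. Pass to a subsequence along which $\sa/N$ converges, first as $L\to\infty$ and then, for $\rho_0$, as $\mu\downarrow0$. This gives the stated estimate at every continuity point of $\rho_\mu([0,\cdot\,])$. Right-continuity extends it to all $\la<1$, and the case $\la=1$ is trivial.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AM93} M. Aizenman and S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \emph{Comm. Math. Phys.} 157 (1993).
\bibitem{AR94} I. L. Aleiner and I. M. Ruzin, Density of states of localized phonons in a pinned Wigner crystal, \emph{Phys. Rev. Lett.} 72 (1994).
\bibitem{AW08} J.-M. Aza\"is and M. Wschebor, A general expression for the distribution of the maximum of a Gaussian field and the approximation of the tail, \emph{Stochastic Process. Appl.} 118 (2008).
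\bibitem{AW09} J.-M. Aza\"is and M. Wschebor, \emph{Level Sets and Extrema of Random Processes and Fields}, Wiley, 2009.
\bibitem{BMPP} M. Baity-Jesi, V. Mart\'in-Mayor, G. Parisi and S. Perez-Gaviro, Soft modes, localization, and two-level systems in spin glasses, \emph{Phys. Rev. Lett.} 115 (2015).
\bibitem{BBM} G. Ben Arous, P. Bourgade and B. McKenna, Landscape complexity beyond invariance and the elastic manifold, arXiv:2105.05051.
\bibitem{BK1} G. Ben Arous and P. Kivimae, The free energy of the elastic manifold, arXiv:2410.19094.
\bibitem{BK2} G. Ben Arous and P. Kivimae, The Larkin mass and replica symmetry breaking in the elastic manifold, arXiv:2410.22601.
\bibitem{BL00} S. G. Bobkov and M. Ledoux, From Brunn--Minkowski to Brascamp--Lieb and to logarithmic Sobolev inequalities, \emph{Geom. Funct. Anal.} 10 (2000).
\bibitem{CT73} J. M. Combes and L. Thomas, Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators, \emph{Comm. Math. Phys.} 34 (1973).
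\bibitem{DHKS} D. Damanik, D. Hundertmark, R. Killip and B. Simon, Variational estimates for discrete Schr\"odinger operators with potentials of indefinite sign, \emph{Comm. Math. Phys.} 238 (2003).
\bibitem{DEHP} B. Dembin, D. Elboim, D. Hadas and R. Peled, Minimal surfaces in random environment, arXiv:2401.06768.
\bibitem{Fo02} M. M. Fogler, Low-frequency dynamics of disordered XY spin chains and pinned density waves: from localized spin waves to soliton tunneling, \emph{Phys. Rev. Lett.} 88 (2002).
\bibitem{FLD18} Y. V. Fyodorov and P. Le Doussal, Hessian spectrum at the global minimum of high-dimensional random landscapes, arXiv:1806.05294.
\bibitem{FLD20} Y. V. Fyodorov and P. Le Doussal, Manifolds pinned by a high-dimensional random landscape: Hessian at the global energy minimum, arXiv:1903.07159.
\bibitem{FLRT} Y. V. Fyodorov, P. Le Doussal, A. Rosso and C. Texier, Exponential number of equilibria and depinning threshold for a directed polymer in a random potential, \emph{Ann. Physics} 397 (2018).
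\bibitem{GC03} V. Gurarie and J. T. Chalker, Bosonic excitations in random media, \emph{Phys. Rev. B} 68 (2003), arXiv:cond-mat/0305445.
\bibitem{IKP87} M. A. Il'in, V. G. Karpov and D. A. Parshin, Parameters of soft atomic potentials in glasses, \emph{Sov. Phys. JETP} 65 (1987).
\bibitem{La70} A. I. Larkin, Effect of inhomogeneities on the structure of the mixed state of superconductors, \emph{Sov. Phys. JETP} 31 (1970).
\bibitem{LB21} E. Lerner and E. Bouchbinder, Low-energy quasilocalized excitations in structural glasses, \emph{J. Chem. Phys.} 155 (2021).
\bibitem{MP91} M. M\'ezard and G. Parisi, Replica field theory for random manifolds, \emph{J. Physique I} 1 (1991).
\bibitem{PLD} T. Pettinari, E. Lerner and G. D\"uring, From non-universal spectra at the RS--RSB transition to the universal $\omega^4$ regime inside the glassy phase, arXiv:2611.27564.
\bibitem{Pr73} A. Pr\'ekopa, On logarithmic concave measures and functions, \emph{Acta Sci. Math. (Szeged)} 34 (1973).
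\bibitem{SVBO} U. Schulz, J. Villain, E. Br\'ezin and H. Orland, Thermal fluctuations in some random field models, \emph{J. Stat. Phys.} 51 (1988).
\bibitem{Se} M. Sellke, On marginal stability in low temperature spherical spin glasses, arXiv:2409.15728.
\bibitem{We81} F. Wegner, Bounds on the density of states in disordered systems, \emph{Z. Phys. B} 44 (1981).
\bibitem{XZ} H. Xu and Q. Zeng, Hessian spectrum at the global minimum and topology trivialization of locally isotropic Gaussian random fields, arXiv:2210.15254.
\end{thebibliography}
\end{document}
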